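\documentclass{article}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{rem}{\begin{remark}\rm}{\end{remark}}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{\hfill$\square$\par\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\rb}{\bar\rho}
\newcommand{\cm}{c_{\max}}
\newcommand{\bx}{\mathbf x}
\newcommand{\avg}[1]{\langle #1\rangle}
\begin{document}

\begin{center}
{\large\bf Internal waves beyond the Boussinesq approximation:\\ \medskip
the maximal speed and the classification of two-layer bores}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf Abstract}\end{center}
\noindent
Steady waves of the Euler equations for a stratified fluid in an infinite $2D$ channel are studied without long-wave or Boussinesq approximations. For an arbitrary stable density profile, continuous or layered, a one-dimensional variational problem is shown to give the maximal wave speed. Every speed between the linear long-wave speed and this maximum is attained, by a solitary wave for almost every speed, and the maximum is attained by a front. For two layers all bores are then classified. Two conjugate states are joined by at most one bore, and this bore exists if and only if an explicit algebraic inequality holds. In particular, for every density ratio there is a critical depth of the lower layer at and below which the bore predicted by long-wave theory does not exist. The critical depth is of order $r^{3/2}$ in the inertia parameter $r$. As it is approached, the bore develops an overhang of unbounded length, and below it the fastest front exceeds the classical limiting speed.

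\section{Introduction}

Large internal waves in a channel are usually described by layer-averaged models. Camassa, Falqui and Ortenzi \cite{CFO} derived the Hamiltonian structure of the long-wave two-layer equations from the Euler system, and studied non-Boussinesq effects by expanding in the inertia parameter $r=(\rho_2-\rho_1)/(\rho_2+\rho_1)$. Here $\rho_1<\rho_2$ are the densities of the upper and lower fluid. Their paper ends by looking to such models for information on the parent Euler system.

The sharpest prediction of the models concerns travelling waves. Take the channel height and gravity equal to one, and let $\lambda$ be the depth of the lower layer at rest. In the Miyata--Choi--Camassa model \cite{CC}, solitary waves fill an interval of speeds. At its upper end they broaden into a \emph{bore}, a front that moves the interface from the level $\lambda$ to the level $h$ and travels at speed $c_b$, where
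\begin{equation}\label{hcb}
h=\frac{\sqrt{\rho_2}}{\sqrt{\rho_1}+\sqrt{\rho_2}},\qquad c_b^2=2h-1 .
\end{equation}
The model has such a bore for every $\lambda\ne h$. Its end states are exact conjugate flows of the Euler equations in the sense of Benjamin \cite{Be}, and conjugate flows are commonly used to predict the limiting speed and form of internal waves \cite{TV,LW}.

Much less is known for the Euler equations themselves. Solitary waves have been constructed by variational and global bifurcation methods \cite{BBT,Am,AT86,LF}. These works prescribe an energy, follow a branch, or impose conditions on the density profile; to our knowledge they do not determine which speeds occur for a general stratification. Small two-layer bores were found by Amick and Turner \cite{AT89}; see also \cite{Mi}. Chen, Walsh and Wheeler \cite{CWW20} continued them to large amplitude within the class of graphs. They recently proved \cite{CWW25} that the elevation family develops a vertical tangent, as computed by Dias and Vanden-Broeck \cite{DV}, and that the depression family either overturns or tends to a gravity current. These results leave open for which depths a bore exists, whether it is unique, and how the elevation family ends.

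We prove the following.
\begin{enumerate}[i)]
\item For any stable stratification, an explicit quotient defines a maximal speed $\cm$. Every supercritical speed up to $\cm$ is attained by a weak solution, which is a solitary wave for almost every speed and a front at $\cm$ (Theorem \ref{thm1}).
\item Two-layer bores are completely classified, with no assumption of monotonicity or of a graph-like interface, and with arbitrary upstream shear. For a fluid at rest upstream, a bore exists if and only if $\lambda>\lambda_c$ and $\lambda\neq h$, where $\lambda_c\in(0,\frac12)$ is an algebraic function of the density ratio. The bore is unique and its interface is analytic (Theorem \ref{thm2}).
\item As $\lambda\downarrow\lambda_c$ the bore splits into two fronts, separated by a state with four layers. For $\lambda<\lambda_c$ one has $\cm>c_b$ (Theorem \ref{thm3}).
\end{enumerate}
The long-wave prediction is thus correct for all depths in the Boussinesq limit, and fails on an interval of depths for each $r>0$.

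Section \ref{s2} sets up the variational problem. In Section \ref{s3} the waves are obtained as shortest paths in a space of vertical profiles, following the ``brake orbit'' method of Alessio and Montecchiari \cite{AM} and a monotonicity argument of the type introduced by Struwe \cite{St}. Section \ref{s4} computes the threshold for two layers. Section \ref{s5} classifies the bores by the sliding method \cite{BN} and a calibration in the spirit of \cite{AAC}. The regularity of the interface is proved in Appendix \ref{app}. Its difficult point is a level at which the weight of the Alt--Caffarelli--Friedman functional \cite{ACF} changes sign. There we use a monotonicity formula of Varvaruca--Weiss type \cite{VW}; related analyses of two-phase stagnation points are in \cite{DJ,CWW25}.

\section{Steady waves in a stratified channel}\label{s2}

The channel is $S=\RR\times(0,1)$, with coordinates $(x,z)$. The density at rest $\rb:[0,1]\to(0,\infty)$ is nonincreasing, nonconstant and continuous at $0$ and $1$. Jumps are allowed. Put $\mu=-d\rb$ and $\bar P(s)=\int_s^1\rb$. We write $\|\cdot\|$ for the norm of $L^2(0,1)$.

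In the frame of a wave of speed $c>0$, label each streamline by its upstream height $\psi$. Bernoulli's law gives the velocity and pressure
\[
\mathbf U=c(\psi_z,-\psi_x),\qquad P=\bar P(\psi)+\rho(\psi-z)+\tfrac12\rho\,(c^2-|\mathbf U|^2).
\]
A \emph{steady wave} is a pair $(\psi,\rho)$ with
\[
\psi\in H^1_{\rm loc}(\bar S),\quad 0\le\psi\le1,\quad \psi=z\ \text{on the walls},\quad \rb(\psi+)\le\rho\le\rb(\psi-),
\]
such that $\psi-z\in H^1(S\cap\{x<0\})$ and
\begin{equation}\label{euler}
\int_S(\rho\,\mathbf U\otimes\mathbf U+P\,{\rm Id}):\nabla\mathbf Y-\rho Y_2=0
\end{equation}
for all smooth compactly supported fields $\mathbf Y$ tangent to the walls. This is the weak form of the momentum equation. Incompressibility and mass conservation hold automatically, because $\nabla\psi=0$ a.e.\ on each level set of $\psi$. A wave with $\psi\not\equiv z$ is \emph{solitary} if $\psi-z\in H^1(S)$. It is a \emph{monotone front} if $\psi$ is monotone in $x$ and $\psi_x\in L^2(S)$.

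Introduce the Lagrangian density
\[
L=\rho|\nabla\psi|^2+G,\qquad G=\rho+\frac2{c^2}\big(\rho(\psi-z)+\bar P(\psi)\big).
\]
Since $c^2L/2=\rho|\mathbf U|^2+P$, equation (\ref{euler}) says that $\int L$ is stationary when $\psi$ and $\rho$ are transported by the flow of $\mathbf Y$. In Yih's variable $\Psi=\int_0^\psi\sqrt{\rb}$, which is a bi-Lipschitz function of $\psi$, we have $L=|\nabla\Psi|^2+G$.

\subsection{The long-wave speed and the maximal speed}

A \emph{profile} is a function $v\in H^1(0,1)$ with $0\le v\le1$, $v(0)=0$ and $v(1)=1$. It need not be monotone. For a density $\rb(v+)\le\rho\le\rb(v-)$, set
\[
K=\int_0^1\rho\,(v'-1)^2dz,\qquad A=2\int_0^1\!\!\int_{v(z)}^z\big(\rho(z)-\rb(t)\big)\,dt\,dz\ \ge0 .
\]
These measure the kinetic and the available potential energy of the column. Define
\begin{equation}\label{speeds}
c_0^2=\sup_{0\ne\varphi\in H^1_0}\frac{\int\varphi^2d\mu}{\int\rb\,\varphi'^2dz},\qquad
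\cm^2=\sup_{v\ne z,\ \rho}\frac{A(v,\rho)}{K(v,\rho)} .
\end{equation}
The first number is the speed of infinitesimal long waves.

Let $e_c(v,\rho)=K-A/c^2$. It differs from $\int_0^1(\rho v'^2+G)\,dz$ by a constant. Let $e_c(v)$ be its minimum over $\rho$, attained by taking $\rho=\rb(v-)$ where $z>v+c^2/2$ and $\rho=\rb(v+)$ elsewhere. The minimum of $G$ over $\rho$ is bounded and lower semicontinuous in $v$. Hence $e_c$, extended by $+\infty$, is lower semicontinuous on $L^2(0,1)$ and has compact sublevel sets. It is nondecreasing in $c$.

\begin{lemma}\label{coer}
One has $c_0\le\cm<\infty$. If $c>c_0$, there are $\delta,\kappa>0$ such that $e_c(v)\ge\kappa\|v'-1\|^2$ whenever $\|v-z\|\le\delta$.
\end{lemma}
\begin{proof}
If $v$ is the inverse of $s\mapsto s+\varepsilon\varphi(s)$, with $\varphi$ Lipschitz, then
\begin{equation}\label{test}
A=\varepsilon^2\int\varphi^2d\mu,\qquad K=\varepsilon^2\int\frac{\rb\,\varphi'^2}{1+\varepsilon\varphi'}\,ds .
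\end{equation}
So $\cm\ge c_0$. For a general profile put $\phi=v-z$. By Fubini's theorem, $A$ is at most the integral of $2|z-s|\,dz\,d\mu(s)$ over the pairs for which $s$ lies between $z$ and $v(z)$. For such pairs $z-s\le\phi^-(z)$ if $z>s$, and $s-z\le\phi^+(z)$ if $z<s$. Therefore
\begin{equation}\label{Abound}
A\le\int\Big(\sup_{|z-s|\le\|\phi\|_\infty}(\phi^+)^2+\sup_{|z-s|\le\|\phi\|_\infty}(\phi^-)^2\Big)d\mu(s)\le CK .
\end{equation}
If the last assertion fails, there are $v_n\to z$ in $L^2$, $v_n\neq z$, with $A_n/K_n\ge c^2-o(1)$. As $K_n$ is bounded, $v_n\to z$ uniformly and $\rho_n\to\rb$ a.e. A subsequence of $(v_n-z)/\sqrt{K_n}$ converges weakly in $H^1_0$, and uniformly, to some $\varphi$ with $\int\rb\varphi'^2\le1$. Then (\ref{Abound}) gives $\limsup A_n/K_n\le\int\varphi^2d\mu\le c_0^2$, a contradiction.
\end{proof}

\begin{rem}
By (\ref{test}), $\cm>c_0$ whenever $\int\rb\,\varphi'^3\ne0$ for the principal long-wave mode $\varphi$. This is the nonvanishing of the quadratic coefficient in the associated KdV equation.
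\end{rem}

\section{Waves of prescribed speed}\label{s3}

\begin{theorem}\label{thm1}
For every $c$ with $c_0<c\le\cm$ there is a steady wave of speed $c$ with $\psi\not\equiv z$. It can be chosen so that:
\begin{enumerate}[i)]
\item for almost every $c\in(c_0,\cm)$ it is a solitary wave, even in $x$;
\item for $c=\cm$ it is a monotone front, whose limit as $x\to+\infty$ attains the second supremum in (\ref{speeds});
\item if $\rb$ is Lipschitz, its velocity is continuous.
\end{enumerate}
Conversely, let $c>\cm$ and $\delta>0$. For any steady wave of speed $c$, $\|\psi_x(x,\cdot)\|$ is essentially bounded away from zero on the set of $x$ where $\|\psi(x,\cdot)-z\|\ge\delta$.
\end{theorem}

The converse excludes monotone fronts faster than $\cm$. It also excludes waves with a crest, that is, a displaced vertical section near which $\|\psi_x\|$ tends to zero.

\medskip\noindent{\bf Proof.}
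For the converse, take $\mathbf Y=(Y(x),0)$ in (\ref{euler}). This shows that $e_c(\psi,\rho)-\|\Psi_x\|^2$ is a.e.\ constant in $x$. Both terms are integrable on $x<0$, so the constant is zero. Hence $\|\Psi_x\|^2\ge(1-\cm^2/c^2)K$, and Poincar\'e's inequality gives the claim. Existence is proved in five steps. We abbreviate $\psi(x,\cdot)$ to $\psi(x)$.

\paragraph{Step 1. A shortest path.}
Let $Z=\{v\ne z: e_c(v)\le0\}$. By Lemma \ref{coer}, $Z$ is compact in $L^2$ and lies at distance greater than $\delta$ from $z$. It is nonempty for $c<\cm$ by definition. It is nonempty for $c=\cm$ by compactness, because one $\delta$ serves for all speeds near $\cm$. Consider
\[
I(\psi)=\int_\RR\big(\|\Psi_x\|^2+e_c(\psi(x))^+\big)\,dx .
\]
If $I(\psi)<\infty$, the path $x\mapsto\psi(x)$ is uniformly continuous in $L^2$ and spends a finite time outside each neighbourhood of $\{z\}\cup Z$. At each end it therefore approaches either $z$ or $Z$. Call $\psi$ a \emph{competitor} if it tends to $z$ at $-\infty$ and approaches $Z$ at $+\infty$. Let $m(c)$ be the infimum of $I$ over competitors; linear interpolation shows that it is finite.

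Translate a minimizing sequence $\psi_n$ so that $\|\psi_n(x)-z\|$ first equals $\delta/2$ at $x=0$. A subsequence converges weakly in $H^1_{\rm loc}$, and in $L^2(0,1)$ locally uniformly in $x$. The limit $\psi$ satisfies $0<I(\psi)\le m(c)$ and tends to $z$ at $-\infty$.

Suppose that $\psi$ also tends to $z$ at $+\infty$. For large $R$ and then large $n$, Lemma \ref{coer} gives $x_n\in[R,2R]$ with $\|\partial_z\psi_n(x_n)-1\|^2\le C/R$. Since $e_c\le K$, we can replace the part $x<x_n$ of $\psi_n$ by a linear interpolation from $z$ at cost $O(1/R)$. This saves at least $I(\psi)/2$, which is impossible. So $\psi$ is a minimizer.

Let $T\le\infty$ be the first $x$ with $\psi(x)\in Z$. Minimality implies that $\psi$ is independent of $x$ for $x\ge T$. By Lemma \ref{coer}, $\psi-z\in H^1(S\cap\{x<0\})$. Let $\rho$ be the optimal density for $\psi$.

\paragraph{Step 2. The Euler equations for $x<T$.}
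Let $\mathbf Y$ be supported in $x<T$, and let $(\psi_t,\rho_t)$ be the transported pair. On the relevant bounded range of $x$, the path $\psi$ stays at a positive distance from $Z$. Also $\psi_t(x)\to\psi(x)$ in $L^2$, uniformly in $x$. Thus $e_c(\psi_t(x))\ge0$ there for small $t$, and
\[
0\le I(\psi_t)-I(\psi)\le\int_S\big(L(\psi_t,\rho_t)-L(\psi,\rho)\big).
\]
The right side is smooth in $t$, and (\ref{euler}) follows. If $T=\infty$, we have a steady wave.

\paragraph{Step 3. Reflection.}
Suppose $T<\infty$, say $T=0$, and reflect the part $x\le0$ of $(\psi,\rho)$ evenly. By parity it suffices to check (\ref{euler}) for fields supported near $x=0$ with $Y_1$ odd and $Y_2$ even in $x$. A field $(Y_1,0)$ is $O(|x|)$, so it can be cut off near $x=0$, and Step 2 applies.

The flow of $(0,Y_2)$ preserves vertical sections, and
\begin{equation}\label{slice}
|e_c(\psi_t(x),\rho_t(x))-e_c(\psi(x))|\le C|t|\,\big(1+|e_c(\psi(x))|\big).
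\end{equation}
Form a competitor as follows. Use $\psi_t$ for $x\le0$. Then follow the profiles $\psi_s(0)$, with $s$ going linearly from $t$ to $0$ over an interval of length $|t|^{1/2}$, and stay at $\psi(0)$ afterwards. On the added interval $e_c\le C|t|$ and $\|\Psi_x\|^2\le C|t|$, so its cost is $O(|t|^{3/2})$.

For $x<0$ near $0$ we have $e_c(\psi(x))>0$. By (\ref{slice}), the negative part of $e_c(\psi_t,\rho_t)$ is $O(|t|)$ and is supported where $0<e_c(\psi(x))\le C|t|$. Its integral is therefore $o(t)$. Minimality now gives
\[
\int_{S\cap\{x<0\}}\big(L(\psi_t,\rho_t)-L(\psi,\rho)\big)\ge-o(|t|),
\]
which is (\ref{euler}). The reflected pair is an even solitary wave.

If $\rb$ is Lipschitz, then $G$ is a Lipschitz function of $\Psi$; extend it by constants outside the range of $\Psi$. Repeat Steps 2 and 3 with the variations $\Psi+t\varphi$, $\varphi\in C_c^\infty(S)$, truncated to that range. Truncation does not increase $I$, and we obtain $|\int\nabla\Psi\cdot\nabla\varphi|\le C\int|\varphi|$. Thus $\Delta\Psi$ is bounded, and iii) follows.

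\paragraph{Step 4. Almost every speed.}
The function $m$ is nondecreasing, since a competitor for $c$ is a competitor for any $c'\in(c_0,c)$. Suppose $T=\infty$ at speed $c$. For large $x$ we have $K(\psi(x))\ge2\kappa_1>0$. The set $\mathcal E$ of large $x$ with $0<e_c(\psi(x))\le\kappa_1$ has infinite measure. On it $A\ge c^2\kappa_1$, so $e_{c'}\le e_c-\kappa_2(c-c')$ for some $\kappa_2>0$. Hence
\[
\frac{m(c)-m(c')}{c-c'}\ge\int_{\mathcal E}\min\Big(\frac{e_c(\psi(x))}{c-c'},\kappa_2\Big)dx\longrightarrow\infty\qquad(c'\uparrow c).
\]
A monotone function has a finite derivative almost everywhere. This proves i).

\paragraph{Step 5. The front.}
For $c=\cm$ we have $e_c\ge0$, so the positive part in $I$ can be dropped. Writing $\wedge,\vee$ for the pointwise minimum and maximum, we then have
\begin{equation}\label{mod}
I(\psi\wedge\chi)+I(\psi\vee\chi)=I(\psi)+I(\chi).
\end{equation}
One of $\psi\wedge z$ and $\psi\vee z$ is a competitor. The other then has zero action and equals $z$. Say $\psi\le z$; the other case is symmetric.

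For fixed $\tau$, $\|\psi(x-\tau)-\psi(x)\|\to0$ as $x\to\pm\infty$. So finite minima and maxima of translates of $\psi$ are competitors. By (\ref{mod}) and induction, they are minimizers. A decreasing sequence of such minima converges to
\[
\hat\psi(x,z)=\inf_{x'\le x}\psi(x',z),
\]
and $I(\hat\psi)\le m(c)$. Since $\hat\psi\le\psi$, this path stays away from $z$ at $+\infty$. It tends to $z$ at $-\infty$, because
\[
\|\hat\psi(x)-z\|^2\le2\int_{S\cap\{x'<x\}}|\psi-z|\,|\psi_x| .
\]
Thus $\hat\psi$ is a monotone minimizer, and its limit at $+\infty$ belongs to $Z$. It minimizes $\int L$ under all compactly supported perturbations, so it satisfies (\ref{euler}), and iii) holds as before. \hfill$\square$

\section{Conjugate states of a two-layer fluid}\label{s4}

A \emph{bore} is a steady two-layer flow, irrotational in each layer, with the following properties. The interface $\Gamma$ is a connected $C^2$ curve, embedded in $S$ and closed in the plane. It separates an upper layer $\Omega_1$ from a lower layer $\Omega_2$, and the velocity is $C^1$ up to the boundary of each. For large $|x|$ the interface is a graph, whose height tends to different limits $a,b\in(0,1)$ as $x\to-\infty,+\infty$. At each end, the velocity in each layer tends uniformly to a constant horizontal vector. Reflecting $x$ if necessary, we take $a<b$.

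In $\Omega_j$, multiply the stream function that vanishes on $\Gamma$ by $\pm\sqrt{\rho_j/(\rho_2-\rho_1)}$, with the sign that makes it nonnegative above $\Gamma$ and nonpositive below. The resulting function $u$ satisfies
\begin{equation}\label{fb}
\begin{gathered}
\Delta u=0\ \text{ in }\Omega_1\cup\Omega_2,\qquad u|_{z=0}=-m_2,\qquad u|_{z=1}=m_1,\\
u=0\quad\text{and}\quad q_2^2-q_1^2=w(z):=2(p-z)\quad\text{on }\Gamma .
\end{gathered}
\end{equation}
Here $m_1,m_2\ge0$ and $p$ are constants, and $q_j$ is the trace of $|\nabla u|$ from $\Omega_j$. We identify a bore with $u$, which ignores the direction of flow in each layer.

Let $V(z,s)$ equal $w^+(z)$ for $s<0$, $w^-(z)$ for $s>0$, and $0$ for $s=0$. Put
\[
E(v)=\int_0^1\big(v'^2+V(z,v)\big)dz,\qquad v(0)=-m_2,\quad v(1)=m_1 .
\]
For $0<\alpha\le\beta<1$, let $v_{\alpha,\beta}$ vanish on $[\alpha,\beta]$ and be linear on either side. Write $v_\eta=v_{\eta,\eta}$. Then $E(v_{\alpha,\beta})=E_2(\alpha)+E_1(\beta)$, where
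\[
E_2(\alpha)=\frac{m_2^2}{\alpha}+\int_0^\alpha w^+,\qquad E_1(\beta)=\frac{m_1^2}{1-\beta}+\int_\beta^1w^- .
\]
For $m_1,m_2>0$, the profile $v_{\alpha,\beta}$ is the unique minimizer of $E$ among those with first zero $\alpha$ and last zero $\beta$.

Conservation of flow force is expressed by the form
\begin{equation}\label{omega}
\omega=(u_z^2-u_x^2+V)\,dz+2u_xu_z\,dx=2u_z\,du+(V-|\nabla u|^2)\,dz ,
\end{equation}
with $V=w^+$ in $\Omega_2$ and $V=w^-$ in $\Omega_1$. It is closed in each layer and vanishes along the walls. Its two restrictions to $\Gamma$ agree, by (\ref{fb}). So its integral has the same value $E_*$ along every path from the bottom to the top.

It follows that $W(\eta)=E_2(\eta)+E_1(\eta)-E_*$ vanishes at $a$ and $b$. The Bernoulli condition at infinity says that
\[
W'(\eta)=w(\eta)-\frac{m_2^2}{\eta^2}+\frac{m_1^2}{(1-\eta)^2}
\]
vanishes there too. Since $\eta(1-\eta)W$ is a monic quartic, comparison of coefficients gives
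\begin{equation}\label{conj}
W=\frac{(\eta-a)^2(\eta-b)^2}{\eta(1-\eta)},\quad m_2=ab,\quad m_1=(1-a)(1-b),\quad p=a+b-\tfrac12 .
\end{equation}
Thus $(a,b)$ determines the whole problem. For any $0<a<b<1$ we take (\ref{conj}) as the definition of the constants, with $E_*=E(v_a)=E(v_b)$. The reflection $u\mapsto-u(-x,1-z)$ exchanges $(a,b)$ and $(1-b,1-a)$. If the fluid is at rest at one end, with lower depth $\lambda$, then (\ref{conj}) gives $\{a,b\}=\{\lambda,h\}$ and the speed $c_b$ of (\ref{hcb}).

\subsection{The threshold}

The level $p$ lies between $a$ and $b$ exactly when $a<\frac12<b$. In that case define
\begin{equation}\label{Delta}
\begin{split}
\mathcal D(a,b)={}&\min_{a\le\alpha\le p}\Big\{\frac{a^2b^2}{\alpha}-(p-\alpha)^2\Big\}
+\min_{p\le\beta\le b}\Big\{\frac{(1-a)^2(1-b)^2}{1-\beta}-(\beta-p)^2\Big\}\\
&-2(a-\tfrac12)(b-\tfrac12)-\tfrac14 .
\end{split}
\end{equation}
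The expression being minimized is $E(v_{\alpha,\beta})-E_*$. Call $(a,b)$ \emph{admissible} unless $a<\frac12<b$ and $\mathcal D(a,b)\le0$.

\begin{lemma}\label{1d}
If $(a,b)$ is admissible, the minimizers of $E$ are $v_a$ and $v_b$. Otherwise the minima in (\ref{Delta}) are attained at a unique pair with $a<\alpha<p<\beta<b$. If $\mathcal D=0$, the minimizers of $E$ are $v_a$, $v_b$ and this $v_{\alpha,\beta}$.

For each $b\in(\frac12,1)$ there is $a_c(b)\in(0,\frac12)$ such that $\mathcal D(a,b)$ has the sign of $a-a_c(b)$.
\end{lemma}
\begin{proof}
We have $E_1'>0$ on $(0,p]$ and $E_2'<0$ on $[p,1)$. Moreover $W'\le0$ on $(0,a]$ and $W'\ge0$ on $[b,1)$. Hence $E_2'$ can vanish only in $(a,p)$, and $E_1'$ only in $(p,b)$.

A minimizer of $E$ is of the form $v_{\alpha,\beta}$. If $\alpha=\beta$, it is $v_a$ or $v_b$. If $\alpha<\beta$, then $\alpha$ and $\beta$ are local minima of $E_2$ and $E_1$, so $a<\alpha<p<\beta<b$. The cubic $\alpha^2E_2'=2\alpha^2(p-\alpha)-m_2^2$ changes sign from negative to positive at most once on $(0,p)$. So $\alpha$ is unique, and similarly $\beta$. Together with $W(p)>0$, this proves the first part.

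Suppose $\mathcal D\le0$, and put $k_2=m_2/\alpha$, $k_1=m_1/(1-\beta)$. Then $k_2^2=2(p-\alpha)$ and $k_1^2=2(\beta-p)$. Since
\[
E_2(p)+E_1(\beta)>E_2(\beta)+E_1(\beta)\ge E_*,
\]
we have $E_2(\alpha)<E_2(p)$. This reads $m_2^2<\alpha p(p-\alpha)$, that is, $k_2^2>p$. Similarly $k_1^2>1-p$, so $k_1+k_2>1$. Also $k_2<b$ and $k_1>1-b$. At fixed $\alpha,\beta,b$, the $a$-derivative of the expression in (\ref{Delta}) is
\[
(k_1-1+b)^2-(b-k_2)^2=(k_1+k_2-1)\big[(k_1-1+b)+(b-k_2)\big]>0 .
\]
So wherever $\mathcal D\le0$, a small decrease of $a$ strictly decreases $\mathcal D$.

As $a\to0$, the choice $(\alpha,\beta)=(a,b)$ gives a value tending to $-(b-\frac12)^2<0$. On the other hand, $\mathcal D\le0$ implies $(1-b)^2<k_1^2<1-2a$, which fails near $a=\frac12$. The last assertion follows by continuity.
\end{proof}

\begin{rem}
Put $\lambda_c=a_c(h)$. For $\rho_1/\rho_2=1/4$ one finds $h=2/3$ and $\lambda_c\approx0.072$. Near the Boussinesq limit write $b=\frac12+\varepsilon$, $a=k\varepsilon^{3/2}$ and $\alpha=\varepsilon t$. The local minimum of $E_1$ is then at $\beta=b+O(a^2)$, and
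\[
E(v_{\alpha,\beta})-E_*=\varepsilon^2\Big(\frac{k^2}{4t}-(1-t)^2+o(1)\Big).
\]
The minimum over $t\in(0,1]$ vanishes for $k^2=16/27$. Since $h=\frac12+\frac r4+o(r)$, we obtain $\lambda_c\sim r^{3/2}/(6\sqrt3)$ as $r\to0$.
\end{rem}

\section{Classification of the bores}\label{s5}

\begin{theorem}\label{thm2}
Let $0<a<b<1$. A bore with end levels $a,b$ exists if and only if $(a,b)$ is admissible. It is unique up to translation. Its interface is an analytic curve $x=X(z)$, $a<z<b$, and $u_x<0$ in $S$, including both sides of $\Gamma$.

In particular, a bore advancing into two layers at rest exists if and only if $\lambda_c<\lambda<1$ and $\lambda\ne h$.
\end{theorem}

The Boussinesq limit corresponds to $h=\frac12$, for which every $\lambda\neq h$ is admissible.

\subsection{Uniqueness}

\begin{prop}\label{uniq}
Two bores with the same end levels are translates of each other. Every bore satisfies $v_b<u<v_a$ and $u_x<0$ in $S$, including both sides of $\Gamma$.
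\end{prop}
\begin{proof}
By the maximum principle and Hopf's lemma, $u\ne0$ off $\Gamma$ and $q_1,q_2>0$.

\emph{Strong comparison.} Let $\tilde u\le u$ be bounded solutions of (\ref{fb}). Their difference is harmonic in $\Omega_2$ and in $\tilde\Omega_1$. If it vanishes in either region, the interfaces and hence the solutions coincide. Otherwise it is positive in both. At a common point of the interfaces, Hopf's lemma would then give $\tilde q_2>q_2$ and $\tilde q_1<q_1$, contrary to (\ref{fb}). So $\tilde u<u$ in $S$. Hopf's lemma at the walls shows that $(u-\tilde u)/(z(1-z))$ has a positive lower bound on bounded sets.

\emph{Bounds.} Suppose that $\Gamma$ has a lowest point, at height $\eta\le a$. The maximum principle in $\{z<\eta\}$ and in $\Omega_1$ gives $u\le v_\eta$. At that point $q_2>m_2/\eta$ and $q_1\le m_1/(1-\eta)$. Hence $W'(\eta)>0$, which is false. So $\Gamma\subset\{z>a\}$ and $u\le v_a$. Symmetrically, $\Gamma\subset\{z<b\}$ and $u\ge v_b$. Both inequalities are strict by strong comparison.

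\emph{Comparison at the ends.} Consider a half-strip $x\le x_0$ in which the heights of the interfaces of $u,\tilde u$, and their gradients in each layer, are close enough to those of $v_a$. We claim that $\tilde u\le u$ on $x=x_0$ implies $\tilde u\le u$ in the half-strip.

Let $H(x,s)$ be the height at which $u=s$, and put $F(\xi)=(1+\xi_1^2)/\xi_2$. Then (\ref{fb}) becomes
\[
\iint DF(\nabla H)\cdot\nabla\varphi\,dx\,ds+\int w(H)\,\varphi\big|_{s=0}\,dx=0
\]
for test functions vanishing on the walls. So $d=H-\tilde H$ satisfies
\[
Q(d,\varphi):=\iint\mathbb A\nabla d\cdot\nabla\varphi-2\int d\,\varphi\big|_{s=0}=0 .
\]
The symmetric matrix $\mathbb A$ is uniformly close to ${\rm diag}(2k,2k^3)$, where $k$ is the slope of $v_a$ in the corresponding layer. By the Cauchy--Schwarz inequality,
\[
\int2k^3\varphi_s^2\,ds\ge\Big(\frac{2m_2^2}{a^3}+\frac{2m_1^2}{(1-a)^3}\Big)\varphi(0)^2=\big(2+W''(a)\big)\varphi(0)^2 .
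\]
Since $W''(a)>0$, we get $Q(\varphi,\varphi)\ge\kappa\iint|\nabla\varphi|^2$. Take $\varphi=e^{2\varepsilon x}d^+$, which vanishes at $x=x_0$. This gives
\[
\iint|\nabla(e^{\varepsilon x}d^+)|^2\le C\varepsilon^2\iint(e^{\varepsilon x}d^+)^2 .
\]
For small $\varepsilon$, Poincar\'e's inequality in $s$ forces $d^+=0$, which proves the claim. The same argument applies at the other end.

\emph{Sliding.} Let $\tilde u_\tau=\tilde u(\cdot+\tau,\cdot)$. Fix $R$ so that the comparison at the ends applies for $|x|\ge R$. After division by $z(1-z)$, the function $u-v_b$ has a positive lower bound for $x\le R$, and $v_a-\tilde u$ has one for $x\ge-R$. In the same weighted sense, as $\tau\to\infty$, we have $\tilde u_\tau\to v_b$ on $x\ge-\tau/2$ and $u\to v_a$ on $x\le-\tau/2$. Hence $\tilde u_\tau\le u$ on $-R-\tau\le x\le R$ for all large $\tau$. Comparison at the ends extends this to $S$.

Decrease $\tau$ to the last value $\tau_*$ at which the inequality holds. This value is finite because $u<v_a$. If $\tilde u_{\tau_*}\ne u$, strong comparison preserves the inequality on any fixed bounded range of $x$ for slightly smaller $\tau$. Comparison at the ends then preserves it everywhere, a contradiction. So $\tilde u_{\tau_*}=u$. Taking $\tilde u=u$ gives $\tau_*=0$, and therefore $u_x\le0$.

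The strong maximum principle gives $u_x<0$ in each layer. Suppose $u_x=0$ at a point of $\Gamma$. The tangent there is horizontal, and $u_z$ has the same sign on both sides. By Hopf's lemma, $u_{xz}$ has opposite strict signs on the two sides. But differentiating the Bernoulli condition along $\Gamma$ shows that $u_zu_{xz}$ has the same value on both sides. This is a contradiction.
\end{proof}

\subsection{Nonexistence and existence}

A \emph{local minimizer} is a function that minimizes $\int\big(|\nabla u|^2+V(z,u)\big)$ under compactly supported perturbations.

\begin{prop}\label{reg}
Let $0<a<b<1$ be arbitrary. Let $u$ be a local minimizer in $S$ that is nonincreasing in $x$ and tends to $v_a$ and $v_b$ as $x\to-\infty$ and $x\to+\infty$. Then $u$ is a bore with analytic interface.
\end{prop}
The proof is given in Appendix \ref{app}.

\medskip\noindent{\bf Proof of Theorem \ref{thm2}.}
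Suppose that a bore exists and $(a,b)$ is not admissible. Let $v=v_{\alpha,\beta}$ be given by Lemma \ref{1d}, so that $E(v)\le E_*$ and $v_b<v<v_a$ on $(0,1)$. By Proposition \ref{uniq}, the equation $u(x,z)=v(z)$ defines a piecewise $C^1$ curve $x=x(z)$, $0<z<1$. For $\alpha\le z\le\beta$ this curve runs along $\Gamma$. There we evaluate $\omega$ from the side on which $V=0$, namely from $\Omega_1$ if $z<p$ and from $\Omega_2$ if $z>p$. Along the whole curve, (\ref{omega}) then gives
\[
\omega=\big(v'^2+V(z,v)-(v'-u_z)^2-u_x^2\big)\,dz .
\]
Integrate over $\varepsilon<z<1-\varepsilon$, join the endpoints vertically to the walls, and let $\varepsilon\to0$. Since $\nabla u$ is bounded, we obtain
\[
E(v)-E_*=\int_0^1\big((v'-u_z)^2+u_x^2\big)\,dz>0 ,
\]
a contradiction.

Now let $(a,b)$ be admissible. By reflection we may assume $b>\frac12$; if $b\le\frac12$, the reflected pair has both levels at least $\frac12$ and is admissible. Choose densities with $h=b$, and let $\rb$ be the two-layer profile with $\lambda=a$. For any speed $c$ put
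\[
u=\frac{c}{\sqrt{\rho_2-\rho_1}}\int_\lambda^\psi\sqrt{\rb},\qquad p=\lambda+\frac{c^2}2 .
\]
With the optimal density, $c^2L/(\rho_2-\rho_1)$ equals $|\nabla u|^2+V(z,u)$ up to a function of $z$ alone. For $c=c_b$ the constants are those of (\ref{conj}), and $e_c$ is a positive multiple of $E-E_*$. Lemma \ref{1d} shows that $\cm=c_b$ and that $Z$ consists of $v_b$ alone. Moreover
\[
\frac{\rho_2-\rho_1}{c_0^2}=\frac{\rho_2}{\lambda}+\frac{\rho_1}{1-\lambda}>(\sqrt{\rho_1}+\sqrt{\rho_2})^2=\frac{\rho_2-\rho_1}{c_b^2},
\]
since $\lambda\ne h$. Step 5 of Section \ref{s3} therefore provides a monotone minimizer from $v_a$ to $v_b$. The restriction $-m_2\le u\le m_1$ on perturbations is removed by truncation. By Proposition \ref{reg}, this minimizer is a bore. The remaining assertions follow from Proposition \ref{uniq}. \hfill$\square$

\subsection{The end of the elevation family}

\begin{theorem}\label{thm3}
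Fix the densities, and let $\alpha<p<\beta$ be the levels of Lemma \ref{1d} for $(a,b)=(\lambda_c,h)$.
\begin{enumerate}[i)]
\item As $\lambda\downarrow\lambda_c$, suitable translates of the bores converge locally uniformly to $v_{\alpha,\beta}$. Whenever $\alpha<z_1<p<z_2<\beta$,
\[
X(z_1)-X(z_2)\longrightarrow+\infty .
\]
\item If $\lambda<\lambda_c$, then $\cm>c_b$. Downstream, the front of Theorem \ref{thm1} has four layers. From the bottom up they are moving heavy fluid, stagnant light fluid, stagnant heavy fluid and moving light fluid.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\lambda_n\downarrow\lambda_c$. By uniqueness, the bores $u_n$ are the minimizers constructed above. Comparison with a linear interpolation bounds their actions uniformly. Translate them so that $\int u_n(0,z)\,dz=\int v_{\alpha,\beta}\,dz$. By the compactness of minimizers recalled in Appendix \ref{app}, a subsequence converges to a monotone local minimizer of finite action for the critical parameters. Its limits at $\pm\infty$ minimize $E$, so they are among $v_a,v_{\alpha,\beta},v_b$.

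They cannot be $v_a$ and $v_b$, because Proposition \ref{reg} would then give a bore for a pair that is not admissible. By the normalization, one of them is therefore $v_{\alpha,\beta}$. After further translations, $u_n\to v_{\alpha,\beta}$ locally uniformly. For any $R$, the nondegeneracy property (R1) of Appendix \ref{app} gives $u_n(x,z_1)\ge0\ge u_n(x,z_2)$ for $|x|\le R$ and large $n$. Hence $X(z_1)-X(z_2)\ge2R$. As the sequence was arbitrary, i) follows.

If $\lambda<\lambda_c$, then $\mathcal D<0$. So $e_{c_b}$ takes negative values and $\cm>c_b$. The downstream profile of the front minimizes $E$ for the constants associated with $\cm$. It is therefore some $v_{\alpha',\beta'}$. If $\alpha'=\beta'$, it would be a two-layer state conjugate to rest, which by (\ref{conj}) forces the speed $c_b$. So $\alpha'<\beta'$. The signs of $E_1'$ and $E_2'$ give $\alpha'<\lambda+\cm^2/2<\beta'$. The optimal density on $(\alpha',\beta')$ is $\rho_1$ below this level and $\rho_2$ above it.
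\end{proof}

\section{Conclusions and discussion}

The quotient $A/K$ determines the range of supercritical wave speeds in a stratified channel. It must be maximized over all profiles, including those with stagnant or inverted layers. Layer-averaged models retain only the profiles $v_\eta$. For two layers, this restriction is harmless in deciding the existence of bores exactly when $\lambda>\lambda_c$. Since $\lambda_c$ is of order $r^{3/2}$, the failure below the threshold is not captured by an expansion in integer powers of $r$ at fixed depth. By uniqueness, the families of \cite{CWW20,CWW25} are contained in the family of Theorem \ref{thm2}, and Theorem \ref{thm3} describes how its elevation part ends.

Some questions remain. When $\rb$ has jumps, the solitary waves of Theorem \ref{thm1} and the fronts of Theorem \ref{thm3} ii) are obtained as weak solutions. We do not claim that their interfaces are connected or everywhere smooth. We have not identified the null set of speeds at which the shortest path fails to give a solitary wave. Finally, all the results concern steady flows, and do not address their Kelvin--Helmholtz instability.

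\appendix
\section{Proof of Proposition \ref{reg}}\label{app}

Since $V$ is bounded, comparison with harmonic replacements shows that local minimizers are locally H\"older continuous, and harmonic where they do not vanish. Locally bounded families are precompact, locally uniformly and in $H^1_{\rm loc}$, and their limits are local minimizers. This remains true when $p$ varies. Below the level $p$, a local minimizer is harmonic in any open set where it is nonnegative. Above that level, it is harmonic in any open set where it is nonpositive.

We use two published results on planar local minimizers of $\int\big(|\nabla u|^2+w\,\mathbf 1_{\{u<0\}}\big)$, with $w$ smooth and positive.
\begin{itemize}
\item[(R1)] If $\sup_{B_R}u^-\le\kappa R\,(\inf_{B_R}w)^{1/2}$, then $u\ge0$ in $B_{R/2}$. Here $\kappa>0$ depends at most on $\sup_{B_R}w/\inf_{B_R}w$ \cite{ACF}.
\item[(R2)] The set $\partial\{u<0\}$ is locally a $C^{1,\gamma}$ curve, $u$ is $C^{1,\gamma}$ up to it from each side, and $q_2^2-q_1^2=w$ on it. The estimates are uniform along sequences that converge uniformly to a two-plane solution \cite{ACF,Ca,DFS}.
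\end{itemize}
These apply to $u$ in $\{z<p\}$, and to $-u$ in $\{z>p\}$. Monotonicity gives $v_b\le u\le v_a$, and the limits at infinity are uniform by Dini's theorem.

\paragraph{Step 1. Zeros off the level $p$.}
The function $u$ cannot vanish on a disc in $\{z<p\}$. Such a disc would lie above $z=a$. On the union of the leftward rays issuing from it, $u$ would be nonnegative, hence harmonic, hence zero. This contradicts $u\to v_a$.

Every zero below the level $p$ therefore lies on $\partial\{u<0\}$. By (R2), the zero set near it is a $C^{1,\gamma}$ curve. On the other side $u$ is harmonic and positive, so $q_1,q_2>0$ by Hopf's lemma. The case $z>p$ is symmetric.

\paragraph{Step 2. An expansion on the level $p$.}
Let $\bx_0$ lie on $z=p$, and write $\avg{\cdot}_R$ for the mean over $B_R(\bx_0)$. On this disc $V\le2R$. So the harmonic replacement $f$ of $u$ satisfies $\avg{|\nabla(u-f)|^2}_R\le2R$. Campanato's iteration gives a vector $\xi_0$ with
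\begin{equation}\label{exp}
\avg{|\nabla u-\xi_0|^2}_R\le CR .
\end{equation}

\paragraph{Step 3. If $u(\bx_0)=0$, then $\xi_0\ne0$.}
Suppose $\xi_0=0$. The functions $R^{-3/2}u(\bx_0+R\,\cdot)$ are local minimizers for the weight $w=-2z$, and (\ref{exp}) makes them precompact. The quantity
\[
M(R)=R^{-3}\int_{B_R}\big(|\nabla u|^2+V\big)-\tfrac32R^{-4}\int_{\partial B_R}u^2
\]
is bounded. Comparing $u$ with the $\frac32$-homogeneous extension of its trace on $\partial B_R$ gives
\[
M'(R)\ge R^{-3}\int_{\partial B_R}\Big(\partial_Ru-\frac{3u}{2R}\Big)^2 .
\]
So every limit as $R\to0$ has the form $u_0=R^{3/2}g(\theta)$. It is a local minimizer and is nonincreasing in $x$. Each component of $\{g\ne0\}$ is an arc of length $2\pi/3$.

By monotonicity, the closure of a positive arc contains $\theta=\pi$. Its counterclockwise endpoint $\theta_1$ thus lies in $[\pi,5\pi/3]$. We claim that a negative arc begins at $\theta_1$. Otherwise $u_0\ge0$ near the ray $\theta=\theta_1$. If $\theta_1>\pi$, then $u_0$ is harmonic near that ray, and the strong maximum principle is violated. If $\theta_1=\pi$, Step 2 applied to $u_0$ at a point of the ray forces $g'(\pi-)=0$, which is false.

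In the same way, a positive arc begins where each negative arc ends. If $g\not\equiv0$, the circle is therefore covered by three arcs of alternating signs, which is impossible. Hence $u=o(R^{3/2})$ at $\bx_0$.

By Step 1 and (R1), $u$ then has no zeros near $\bx_0$ in the cone $\{z-p>|\bx-\bx_0|/4\}$. So $|u|$ is positive and harmonic there. The opening $\vartheta$ of this cone exceeds $2\pi/3$, and comparison gives $|u|\ge\kappa R^{\pi/\vartheta}$ on its axis. This contradicts $u=o(R^{3/2})$.

\paragraph{Step 4. Regularity when $\xi_0\ne0$.}
Let $R_0$ be small, and fix a centre $\bx_1=(x_1,z_1)\in B_{R_0}(\bx_0)$. Means are now taken over $B_R(\bx_1)$, $R\le R_0$. For $t\in[|\xi_0|/2,2|\xi_0|]$ and a unit vector $\nu$, put
\[
\sigma_t(s)=\big(t^2+V(z_1,s)\big)^{1/2},\qquad D(R;t,\nu)=\avg{|\nabla u-\sigma_t(u)\nu|^2}_R .
\]
Constants below may depend on $\xi_0$. We have
\[
|\nabla u-\sigma_t(u)\nu|^2=|\nabla u|^2+V(z_1,u)+t^2-2\partial_\nu\big(\sigma_t(u)u\big).
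\]
The integral of the last term depends only on the trace of $u$. Thus $u$ minimizes $D$, among functions with the same trace, up to an error $4R$.

Let $y=u/\sigma_t(u)$, and let $f$ be its harmonic replacement in $B_R(\bx_1)$. Using the competitor $\sigma_t(f)f$ and the bound $V(z_1,\cdot)\le2R_0$, we find
\[
t^2\avg{|\nabla y-\nu|^2}_R\le D\le(t^2+2R_0)\avg{|\nabla f-\nu|^2}_R+4R .
\]
By orthogonality, $\avg{|\nabla(y-f)|^2}_R\le C(R_0D+R)$. The vector $\xi=\nabla f(\bx_1)$ satisfies
\[
|\xi-\nu|^2\le D/t^2,\qquad\avg{|\nabla f-\xi|^2}_{\theta R}\le C\theta^2D\quad(0<\theta\le\tfrac12).
\]
For small $D$ put $t'=t|\xi|$ and $\nu'=\xi/|\xi|$. Since $\sigma_{t'}^2-|\xi|^2\sigma_t^2=(1-|\xi|^2)V(z_1,\cdot)$, we obtain
\[
D(\theta R;t',\nu')\le C(\theta^2+R_0\theta^{-2})D+C\theta^{-2}R,\qquad|t'\nu'-t\nu|\le\sqrt D .
\]
Choose $\theta$, and then $R_0$, so that the coefficient of $D$ is at most $\theta/2$. Start from $t\nu=\xi_0$, for which $D(R_0)\le CR_0$ by (\ref{exp}). Iteration produces a vector $\zeta(\bx_1)$, within $C\sqrt{R_0}$ of $\xi_0$, such that
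\[
D\big(R;|\zeta|,\zeta/|\zeta|\big)\le CR\qquad(R\le R_0).
\]
Comparing discs with nearby centres shows that $\zeta$ is $C^{0,1/2}$. At Lebesgue points,
\[
\nabla u=\big(|\zeta|^2+V(z,u)\big)^{1/2}\,\zeta/|\zeta| .
\]
So $u$ is Lipschitz and strictly increasing along $\xi_0$. Its zero set is a $C^{1,1/2}$ curve with normal $\zeta/|\zeta|$, and $u$ is $C^{1,1/2}$ up to this curve from each side. On it $q_1,q_2>0$ and $q_2^2-q_1^2=w^+-w^-=w$. Note that this step used (\ref{exp}) only at the scale $2R_0$.

\paragraph{Step 5. Conclusion.}
The zero set is now a $C^{1,\gamma}$ one-dimensional manifold on which $q_1,q_2>0$. The partial hodograph transformation turns (\ref{fb}) locally into an elliptic transmission problem in divergence form. Difference quotients and Schauder estimates give $C^{2,\gamma}$ regularity, and analyticity follows from \cite{KNS}.

Translates of $u$ towards either end converge to $v_a$ or $v_b$, uniformly and in $H^1_{\rm loc}$. Apply (R2) if the limiting level differs from $p$, and Step 4 if it equals $p$. It follows that the zero set is a single graph for large $|x|$, and that the velocities converge uniformly. The maximum principle excludes closed components. So the zero set is a single curve, and $u$ is a bore. \hfill$\square$

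\end{document}
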